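# Optimal Rejection Trade-offs and Constant Recourse on Unrelated Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choudhury, Das, Garg and Kumar asked how well an online scheduler can do if it may reject an ε-fraction of the jobs. We answer this up to constant factors on unrelated machines. For the ℓ_p norm of weighted flow time, the optimal competitive ratio is Θ(ε^{−(2−1/p)}) for every 1 ≤ p ≤ ∞. One deterministic algorithm attains all these bounds at once and is O(ε^{−2})-competitive for every symmetric norm. For load balancing, the optimal deterministic ratio is Θ(log(1/ε)), and it suffices to reassign an ε-fraction of the jobs instead of rejecting them. The same method gives a (2+δ)-competitive algorithm with O_δ(1) amortized reassignments per job. Previously, a constant ratio with constant recourse was not known even for restricted assignment.

## 1. Introduction

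### 1.1 The model

Jobs $1,2,\dots,n$ arrive at times $r_1\le r_2\le\cdots$. On arrival, job $j$ reveals a size $p_{ij}\in(0,\infty]$ for each machine $i$, at least one of them finite. It also reveals a *flow weight* $w_j>0$ and a *rejection weight* $v_j>0$. *Restricted assignment* is the case $p_{ij}\in\{p_j,\infty\}$. The flow time $F_j$ is the completion time of $j$ minus $r_j$. We write $v(S)=\sum_{j\in S}v_j$ and assume $0<\varepsilon\le 1/2$.

In the rejection model of [CDGK], the algorithm may reject a job on arrival or later. At all times, the rejected weight must be at most $\varepsilon V$, where $V$ is the rejection weight released so far. The cost is a norm of the vector $(w_jF_j)$, in which rejected jobs count as zero. The objective $(\sum w_jF_j^p)^{1/p}$ is covered by using flow weights $w_j^{1/p}$.

The offline schedule must complete every job. It may preempt and migrate jobs, but may not run a job on two machines at once. Its flow times are denoted $F_j^*$. Our flow-time algorithms use *immediate dispatch*: each job is assigned on arrival and never migrates. They use no extra speed and no estimate of the optimum.

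In *load balancing*, jobs are assigned on arrival, and the cost is the largest total size on a machine. When *recourse* is allowed, moving $j$ to another machine costs $v_j$.

### 1.2 Previous results

Without rejection, online load balancing has competitive ratio $\Theta(\log m)$ on $m$ machines [ANR, AAFPW]. Maximum weighted flow time has no constant-competitive algorithm even with a constant speedup [ABFGK].

The table lists the best previous bounds we know. RA means that a bound is for restricted assignment. All our upper bounds are for unrelated machines.

| Problem | Previous | This paper |
|---|---|---|
| Maximum weighted flow time | RA: $O(\varepsilon^{-4})$ if $v=w$, otherwise $O(\varepsilon^{-6})$; lower bound $\Omega(\varepsilon^{-1})$ [CDGK] | $\Theta(\varepsilon^{-2})$ |
| $\ell_p$ norm of flow time | RA: $\varepsilon^{-O(1)}$ [CDK]; unrelated: $p\,\varepsilon^{-O(1)}$, noted in [CDGK] using [AGK, IM] | $\Theta(\varepsilon^{-(2-1/p)})$ |
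| All symmetric norms of flow time at once | None | $\Theta(\varepsilon^{-2})$ |
| Load, with rejection | RA: $O(\log^2\frac1\varepsilon)$ and $\Omega(\log\frac1\varepsilon)$ [CDGK] | $\Theta(\log\frac1\varepsilon)$ |
| Load, with constant amortized recourse | RA: $O(\log\log mn)$ [GKS, BEM]; unrelated: $O(\frac{\log\log n}{\log\log\log n})$, randomized [KLS] | $2+\delta$ |

Krishnaswamy, Li and Suriyanarayana [KLS] also obtain ratio $2+\delta$, but with $O_\delta(\log n)$ amortized recourse.

For non-preemptive scheduling with rejection alone, ratio $O(\varepsilon^{-3})$ is known for total weighted flow time on unrelated machines [GKL, L18]. Ratio $\varepsilon^{-O(1)}$ is known for maximum weighted flow time on related machines [L19].

### 1.3 New results

**Theorem 1 (flow time).**

(a) Suppose $v\equiv1$, so that the budget counts jobs. There is a deterministic algorithm such that, for every offline schedule and every nondecreasing convex $\varphi$ with $\varphi(0)=0$,
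$$\sum_{j\text{ completed}}\varphi\Big(\frac{\varepsilon^2}{2304}\,w_jF_j\Big)\le\varepsilon\sum_j\varphi(w_jF_j^*).$$
It is therefore $2304\,\varepsilon^{-(2-1/p)}$-competitive for all $\ell_p$ norms, $1\le p\le\infty$, and $2304\,\varepsilon^{-2}$-competitive for all symmetric norms, simultaneously.

(b) For arbitrary $v$ and a given $p\in(1,\infty]$, there is a deterministic algorithm with ratio $384\,(\frac p{p-1})^{1/p}\varepsilon^{-(2-1/p)}$. The middle factor is at most $\sqrt2$ for $p\ge2$, and is $1$ for $p=\infty$.

**Theorem 2 (matching lower bound).** For every $p\in[1,\infty]$, every randomized algorithm that rejects at most $\varepsilon n$ jobs in expectation has ratio $\Omega(\varepsilon^{-(2-1/p)})$, with an absolute constant. This holds for restricted assignment in each of two settings:

- (A) $w\equiv1$, and the algorithm uses immediate dispatch.
- (B) The flow weights take two values, and the algorithm may delay dispatch and migrate jobs freely.

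**Theorem 3 (load balancing).** For arbitrary costs $v_j$, there are deterministic algorithms with the following guarantees at all times.

(a) Ratio $O(\log\frac1\varepsilon)$, with no rejections and total reassignment cost at most $\varepsilon V$. The same ratio holds with no reassignments and rejected weight at most $\varepsilon V$. Both are optimal for deterministic algorithms.

(b) For any $0<\delta\le1/2$, ratio $2+\delta$, with no rejections and total reassignment cost $O(\delta^{-2}\log\frac1\delta)\,V$.

The flow-time method has two further consequences. The first covers overloaded systems, in which the offline schedule also drops jobs.

**Theorem 4 (deadlines).** Give job $j$ value $v_j$ and deadline $r_j+D_j$. Let OPT be the largest value that an offline schedule completes on time. A deterministic online algorithm completes value at least $(1-\varepsilon)\mathrm{OPT}$, finishing each of these jobs by time $r_j+16\varepsilon^{-2}D_j$. A stretch of order $\varepsilon^{-2}$ is necessary, even with randomization and migration.

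**Theorem 5 (no preemption).** Let $v=w$, and require a started job to run until it is completed or rejected. There are deterministic algorithms with ratio $O\big((\frac p{p-1})^{1/p}\varepsilon^{-(3-1/p)}\big)$ for $(\sum w_jF_j^p)^{1/p}$, where $p>1$, and ratio $O(\varepsilon^{-4})$ for $\max_j w_jF_j$.

### 1.4 Ideas and credit

For every norm, we dispatch by the greedy rule of Anand, Garg and Kumar [AGK] for the *linear* objective. Gupta, Kumar and Li [GKL] observed that the marginal costs of jobs rejected on arrival give a lower bound on the optimum. Lemma 6 is a version of this fact for any interval of the input. The main new step is a token rule that turns bounds on marginal costs into bounds on individual flow times.

The lower bound uses the machine pairing of [ANR] and, as in [CDGK], job sizes that change over time. What is new is to let a stopped martingale set the sizes.

The load-balancing algorithm is an auction in the spirit of [Ber]. Its potential integrates over density thresholds, as in online allocation with free disposal [FKMMP, DHKMY]. It assigns whole jobs directly and so avoids the online rounding step in which [GKS, KLS] lose their nonconstant factors.

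## 2. Flow-time algorithms

The algorithm has a parameter $\eta\in(0,1)$ and auxiliary weights $u_j>0$, both chosen later. Put
$$y_j=u_jF_j/v_j,\qquad y_j^*=u_jF_j^*/v_j.$$

An arriving job is either *refused* (rejected at once) or *admitted*. Admitted jobs run to completion in a *virtual schedule*. An admitted job that is later rejected remains there as a *ghost*. The real machines copy the virtual schedule and idle while it runs a ghost.

### 2.1 The virtual schedule

Let $Q_i$ be the set of unfinished jobs on virtual machine $i$, and let $q_k$ be the remaining size of job $k$. The machine keeps $Q_i$ in a list sorted by nonincreasing $u_k/q_k$ and runs the first job. Processing only raises the ratio of the first job, so it does not change the order.

When $j$ arrives, define
$$\Delta_{ij}=u_jp_{ij}+\sum_{k\in Q_i}\min(u_jq_k,\;u_kp_{ij}),\qquad \Delta_j=\min_i\Delta_{ij}.$$
If $j$ is admitted, it is inserted into the list of a machine attaining the minimum. Define
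$$\Phi=\sum_i\Big(\sum_{k\in Q_i}u_kq_k+\sum_{\{k,l\}\subseteq Q_i}\min(u_kq_l,\;u_lq_k)\Big),\qquad W_i=\sum_{k\in Q_i}u_k,$$
where $\{k,l\}$ ranges over pairs of distinct jobs. Two properties follow directly.

- **(P1)** Admitting $j$ increases $\Phi$ by $\Delta_j$.
- **(P2)** Between arrivals, $\Phi$ decreases at rate at least $W=\sum_iW_i$.

For (P2), note that the terms involving the first job $k$ on machine $i$ sum to $q_kW_i$.

Let $\Phi_j^-$ and $\Phi_j$ be the values of $\Phi$ just before and just after $j$ is handled. Put $\Phi_0=0$.

**Lemma 6.** Fix any admission decisions. Let $I=\{a+1,\dots,b\}$ and $S\subseteq I$, and let $F^*$ be the flow times of any offline schedule of $S$. Then
$$\sum_{j\in S}\Delta_j+\frac{\Phi_b}2\le 3\sum_{j\in S}u_jF_j^*+\Phi_a+\sum_{j\in I\text{ admitted}}\Delta_j .$$

*Proof.* Delete the jobs after $b$ from the input. This changes no quantity in the statement.

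Fix $j\in S$, a machine $i$ with $p_{ij}<\infty$, and a time $t\ge r_j$. Each job $k$ that is in $Q_i$ when $j$ arrives is either unfinished at time $t$ or receives $q_k$ units of processing during $[r_j,t]$. Jobs of the first kind contribute at most $p_{ij}W_i(t)$ to $\Delta_{ij}$. Jobs of the second kind contribute at most $u_j(t-r_j)$. Hence
$$\Delta_j\le u_jp_{ij}+u_j(t-r_j)+p_{ij}W_i(t).\tag{1}$$

Slow the offline schedule to half speed from time $r_b$ onward. Since $r_j\le r_b$, each flow time at most doubles. Let $z_{ij}(t)$ be the rate at which the slowed schedule runs $j$ on $i$. Then
$$\sum_i\int \frac{z_{ij}(t)}{p_{ij}}\,dt=1,\qquad \sum_i\int z_{ij}(t)\,dt\le F_j^*.$$
Averaging (1) with weights $z_{ij}(t)/p_{ij}$ gives
$$\Delta_j\le3u_jF_j^*+\sum_i\int z_{ij}(t)W_i(t)\,dt.$$
The sum $\sum_jz_{ij}(t)$ is zero before $r_{a+1}$, at most $1$ until $r_b$, and at most $1/2$ afterwards. Therefore
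$$\sum_{j\in S}\Delta_j\le3\sum_{j\in S}u_jF_j^*+\int_{r_{a+1}}^{r_b}W\,dt+\frac12\int_{r_b}^\infty W\,dt.$$
By (P1) and (P2), the first integral is at most $\Phi_a+\sum_{j\in I\text{ admitted}}\Delta_j-\Phi_b$, and the second is at most $\Phi_b$. ∎

### 2.2 The token rule

When $j$ is admitted to machine $i$, record the delays $d_{jk}$ that its admission creates:

- $d_{jj}$ is $p_{ij}$ plus the remaining size of the jobs ahead of $j$;
- $d_{jk}=p_{ij}$ for each job $k$ behind $j$;
- all other $d_{jk}$ are zero.

These numbers satisfy
$$F_k\le\sum_jd_{jk},\qquad \sum_ku_kd_{jk}\le\Delta_j.\tag{2}$$
Both are equalities here, but we need only the inequalities.

> **Token rule.** Job $j$ gives job $k$ an amount $\eta v_j\cdot u_kd_{jk}/\Delta_j$ of tokens. Job $k$ is rejected as soon as its tokens exceed $v_k$.

Thus each job divides its share of the rejection budget among the jobs it delays. Only unfinished jobs receive tokens. Write $\alpha_j=\Delta_j/v_j$.

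**Lemma 7.** At all times, the weight rejected by the token rule is at most $\eta$ times the admitted weight. For every nondecreasing convex $\varphi$ with $\varphi(0)=0$,
$$\sum_{k\text{ completed}}v_k\,\varphi(\eta y_k)\le\eta\sum_{j\text{ admitted}}v_j\,\varphi(\alpha_j).$$
Moreover, every completed job $k$ has $\eta y_k\le\max_{j\text{ admitted}}\alpha_j$.

*Proof.* By (2), job $j$ gives out at most $\eta v_j$ tokens. This proves the first claim.

For a completed job $k$, let $A_{kj}$ be the amount it received from $j$, divided by $v_k$. Then
$$\sum_jA_{kj}\le1,\qquad\sum_kv_kA_{kj}\le\eta v_j,\qquad \eta y_k\le\sum_jA_{kj}\alpha_j.$$
The first inequality holds because $k$ was not rejected, and the other two follow from (2). The bound on $\eta y_k$ is immediate. Jensen's inequality and $\varphi(0)=0$ give $\varphi(\eta y_k)\le\sum_jA_{kj}\varphi(\alpha_j)$. Multiply by $v_k$ and sum over $k$. ∎

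**Proof of the upper bound in Theorem 4.** Set $\eta=\varepsilon/4$ and $u_j=v_j/D_j$. Admit $j$ exactly when $\alpha_j\le1/\eta$. By Lemma 7, every completed job has $F_j/D_j=y_j\le\eta^{-2}$.

Let $A$ be the admitted set, and let $S$ be the set that the optimum completes on time. Apply Lemma 6 to the whole input and cancel the terms in $S\cap A$. This gives
$$\frac{v(S\setminus A)}\eta\le\sum_{j\in S\setminus A}\Delta_j\le3v(S)+\sum_{j\in A\setminus S}\Delta_j\le3v(S)+\frac{v(A\setminus S)}\eta .$$
Hence $v(A)\ge(1-3\eta)v(S)$. The completed value is at least $(1-\eta)v(A)\ge(1-\varepsilon)v(S)$. ∎

### 2.3 Admission without knowing the optimum

Let $X_j$ be the sum of $\Delta_k$ over the refused jobs $k\le j$. When $j$ arrives, compute
$$c_j=X_{j-1}+\Delta_j+\Phi_j^-/2 .$$
We maintain *checkpoints* $j_1<j_2<\cdots$ and numbers $B_1<B_2<\cdots$, starting from $s=0$, $j_0=0$ and $B_0=0$. Job $j$ is handled as follows.

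1. If $c_j>4B_s$, increase $s$ by one and set $j_s=j$ and $B_s=c_j$.
2. Let $x_j=v(\{j_{s-1}+1,\dots,j\})$. Refuse $j$ if $\alpha_j>4B_s/(\eta x_j)$.
3. This step is used only for Theorem 1(a). If $j$ has not been refused, put it in bucket $\lfloor\log_2\Delta_j\rfloor$. Refuse every $\lceil1/\eta\rceil$-th job of each bucket, as in [GKL].
4. If $j$ has not been refused, admit it and apply the token rule.

Note that $j_1=1$. Define
$$I_s=\{j_{s-1}+1,\dots,j_s\},\qquad G_s=\{j_s,\dots,j_{s+1}-1\},$$
where the last $G_s$ ends with the last job. The sets $I_s$ are disjoint, and the sets $G_s$ partition the jobs. By step 1,
$$\max(X_j,\Delta_j)\le c_j\le4B_s\qquad\text{for all }j\in G_1\cup\dots\cup G_s.\tag{3}$$

**Lemma 8.** At all times, the rejected weight is at most $4\eta V$.

*Proof.* Consider any prefix of the input. A job $j\in G_s$ refused in step 2 satisfies
$$v_j<\frac{\eta x_j\Delta_j}{4B_s}\le\eta\,v(I_s\cup G_s)\,\frac{\Delta_j}{4B_s}.$$
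By (3), the values $\Delta_j$ of these jobs sum to at most $4B_s$. So their total weight is at most $\eta\,v(I_s\cup G_s)$. Summing over $s$ gives at most $2\eta V$.

Step 3 is used only when $v\equiv1$, and it refuses at most $\eta V$ jobs. The token rule rejects weight at most $\eta V$. ∎

Fix an offline schedule of all the jobs. Let $\bar y_s=\sum_{j\in I_s}v_jy_j^*/v(I_s)$.

**Lemma 9.** $B_s\le6\,v(I_s)\,\bar y_s$.

*Proof.* Put $a=j_{s-1}$ and $b=j_s$. Lemma 6 holds for arbitrary admission decisions. Apply it with $S=I=I_s$ to the run that agrees with ours before $b$ and refuses $b$. The admitted terms cancel, leaving
$$c_b-X_a\le3\,v(I_s)\bar y_s+\Phi_a .$$
For $s\ge2$ we have
$$X_a+\Phi_a=X_{a-1}+\Delta_a+\Phi_a^-\le2c_a=2B_{s-1}\le B_s/2.$$
For $s=1$ we have $X_a+\Phi_a=0$. Since $c_b=B_s$, the claim follows. ∎

Step 2 and Lemma 9 show that every admitted $j\in G_s$ satisfies
$$\alpha_j\le\frac{24\,\bar y_s}\eta\cdot\frac{v(I_s)}{x_j}\le\frac{24\,\bar y_s}\eta.\tag{4}$$

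### 2.4 Proof of Theorem 1

Take $\eta=\varepsilon/4$. By Lemma 8, the rejection budget is respected.

**Part (a).** Set $u_j=w_j$. Then $y_j=w_jF_j$ and $\alpha_j=\Delta_j$.

Consider the input up to the end of $G_s$. If bucket $\ell$ has had $R_\ell$ refusals, it has had at most $(R_\ell+1)/\eta$ admissions. Summing over the nonempty buckets and using (3),
$$\sum_{j\in G_s\text{ admitted}}\Delta_j\le\frac1\eta\sum_\ell(R_\ell+1)2^{\ell+1}\le\frac{2\cdot4B_s+4\cdot4B_s}\eta\le\frac{144\,|I_s|\,\bar y_s}\eta.$$

Put $t_j=\eta\alpha_j/144$. Over the admitted jobs of $G_s$, the numbers $t_j$ sum to at most $|I_s|\bar y_s$. By (4), each is at most $\bar y_s$. Convexity now gives
$$\sum_{j\in G_s\text{ admitted}}\varphi(t_j)\le\sum_{j\in G_s\text{ admitted}}\frac{t_j}{\bar y_s}\varphi(\bar y_s)\le|I_s|\varphi(\bar y_s)\le\sum_{j\in I_s}\varphi(y_j^*).$$
Sum over $s$ and apply Lemma 7 to the function $t\mapsto\varphi(\eta t/144)$. We obtain
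$$\sum_{k\text{ completed}}\varphi(\eta^2y_k/144)\le\eta\sum_j\varphi(y_j^*),$$
which implies the stated inequality.

The choice $\varphi(t)=t^p$ gives the $\ell_p$ bounds for finite $p$. Next take $\varphi(t)=(t-\tau)_+$ for $\tau\ge0$. The sum of the $k$ largest entries of a nonnegative vector $z$ equals $\min_{\tau\ge0}\big(k\tau+\sum_j(z_j-\tau)_+\big)$. So for every $k$, this sum for $\eta^2y/144$ is at most the same sum for $y^*$. By Ky Fan's dominance theorem, the comparison extends to every symmetric norm, that is, every norm invariant under permutations and sign changes. This includes $\ell_\infty$.

**Part (b).** Set $u_j=w_jv_j^{1-1/p}$. If $p=\infty$, then $y_j=w_jF_j$, and (4) and Lemma 7 give $\max y_j\le24\eta^{-2}\max y_j^*$.

If $p<\infty$, then $v_jy_j^p=(w_jF_j)^p$. The first job of $G_s$ has $v_j\le x_j=v(I_s)$, and each later job of $G_s$ has $x_j-x_{j-1}=v_j$. Thus
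$$\sum_{j\in G_s}v_j\Big(\frac{v(I_s)}{x_j}\Big)^p\le v(I_s)+v(I_s)^p\int_{v(I_s)}^\infty x^{-p}\,dx=\frac p{p-1}\,v(I_s).$$
Jensen's inequality gives $v(I_s)\bar y_s^{\,p}\le\sum_{j\in I_s}v_j(y_j^*)^p$. Combining these facts with (4) and Lemma 7,
$$\eta^p\sum_{k\text{ completed}}v_ky_k^p\le\eta\Big(\frac{24}\eta\Big)^p\frac p{p-1}\sum_jv_j(y_j^*)^p .$$
Take $p$-th roots. ∎

*Remark.* For $p=1$ and arbitrary $v$, random refusal suffices, as suggested in [GKL]. Take $u=w$, refuse each job independently with probability $\varepsilon$, and use no tokens. Lemma 6 gives $\varepsilon\,\mathbb E\sum_j\Delta_j\le3\,\mathrm{OPT}$. So the ratio is $3/\varepsilon$, and the budget is met in expectation.

## 3. The lower bound

Fix an integer $k\ge1$, and set
$$K=k^2,\qquad \mu=\frac1{4k},\qquad R=32kK,\qquad m=2^R,\qquad N_0=2K(4k)^R.$$
Call a job *prompt* if it is completed with $w_jF_j\le K$. Rejected jobs are not prompt.

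**Lemma 10.** In each of the settings (A) and (B), there is a distribution over inputs with a fixed number $n$ of jobs such that:

- every input has a schedule with $w_jF_j^*\le4$ for all $j$;
- every online algorithm has at least $n/(576k)$ non-prompt jobs in expectation.

### 3.1 The input

There are $m$ machines and $R$ rounds. The rounds are grouped into *epochs* of $K$ rounds. Round $t$ occupies the time interval $[2t-2,2t)$.

In round $t$, each machine $i$ gets a sign $\sigma_i(t)=\pm1$, as follows. Before the round, pair up machines that have identical sign histories. In each pair, an independent fair coin gives one machine $+1$ and the other $-1$. The pairing is always possible, because each history of length $t-1$ is shared by $2^{R-t+1}$ machines.

Each machine has a *price*, initially $\rho_i(0)=1$. Let $\bar\rho_i$ be its price at the start of the current epoch. Call $i$ *active* in round $t$ if $\rho_i(t-1)\le2\bar\rho_i$. Set
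$$\rho_i(t)=\begin{cases}\rho_i(t-1)\,(1+\mu\sigma_i(t))&\text{if $i$ is active in round $t$,}\\ \rho_i(t-1)&\text{otherwise.}\end{cases}$$
Each price is a martingale and grows by a factor of at most 3 within an epoch. Paired machines have the same price history, so $\sum_i\rho_i(t)=m$ always.

For a pair in round $t$, let $N=N_0\bar\rho_i$. This is an integer, and $N\ge2K$. The pair receives $4N$ jobs, each of size $1/N$.

- $N$ *shared* jobs may use either machine. They arrive at times $2t-2+l/N$ for $0\le l<N$.
- At time $2t-\frac12$ the coin is revealed. Then $2N$ *private* jobs arrive for the $+1$ machine, and $N$ private jobs arrive for the $-1$ machine.

In (A), all flow weights are 1. In (B), shared jobs have flow weight $2K$ and private jobs have flow weight 1. Each round has $2N_0m$ jobs, so $n=2N_0mR$.

### 3.2 Proof of Lemma 10

**The offline schedule.** Run each shared job on the $-1$ machine as soon as it arrives. Its weighted flow time is at most $2K/N\le1$. Run private jobs in order of arrival in the remaining time.

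Between two consecutive private releases, a machine has 2 free time units if its next sign is $+1$, and 1 free unit otherwise. This equals the private work it receives next. By induction, its private backlog never exceeds 2. Every interval of length 2 contains at least one free unit, so private jobs have flow time at most 4.

**Charging work to machines.** By fixing its random bits, we may assume that the online algorithm is deterministic. Charge the size of each job to machines as follows.

- A private job is charged to its own machine.
- In (A), a shared job is charged to the machine to which it is dispatched. If it is rejected on arrival, it is charged to the first machine of its pair.
- In (B), a prompt shared job is charged according to where its work was done. Any other shared job is charged to the first machine of its pair.

In (B), a prompt shared job has flow time at most $1/2$, so it finishes before its round's coin is revealed. Thus, in both settings, the shared work $s_i(t)$ charged to $i$ in round $t$ depends only on earlier coins. The two values $s_i(t)$ in a pair sum to 1. The total work charged to $i$ in round $t$ is
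$$L_i(t)=s_i(t)+\tfrac32+\tfrac12\sigma_i(t).$$

**Weighted by price, the machines are overloaded.** By the martingale property, and then by averaging over the coins of round $t$,
$$\mathbb E\sum_i\rho_i(R)L_i(t)=\mathbb E\sum_i\rho_i(t)L_i(t)=2m+\frac\mu2\,\mathbb E\sum_{i\text{ active}}\rho_i(t-1).\tag{5}$$

Condition on the history at the start of the epoch, and put $M=\rho_i(t-1)/\bar\rho_i$. Then $\mathbb EM=1$ and $\mathbb EM^2\le(1+\mu^2)^K\le e^{1/16}$. Since $M\le2(M-1)^2$ whenever $M>2$,
$$\mathbb E\big[M\,\mathbf 1_{M>2}\big]\le2(e^{1/16}-1)<\tfrac12.$$
So the last expectation in (5) is at least $m/2$. Summing (5) over all rounds gives
$$\mathbb E\sum_i\rho_i(R)\sum_tL_i(t)\ge2mR+\frac{\mu mR}4=2mR+2mK.$$

The prompt work charged to a machine is performed on that machine by time $2R+K$. Let $U_{i,e}$ be the non-prompt work from epoch $e$ that is charged to $i$. Since the prices sum to $m$,
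$$\mathbb E\sum_{i,e}\rho_i(R)\,U_{i,e}\ge mK.\tag{6}$$

**Counting jobs.** Whether a job is prompt is decided within time $K$ of its release. Hence $U_{i,e}$ depends only on the coins up to round $t_e=\min((e+1)K,R)$. Let $\bar\rho_{i,e}$ be the price of $i$ at the start of epoch $e$. Then $\rho_i(t_e)\le9\bar\rho_{i,e}$, and so
$$\mathbb E[\rho_i(R)U_{i,e}]=\mathbb E[\rho_i(t_e)U_{i,e}]\le9\,\mathbb E[\bar\rho_{i,e}U_{i,e}].$$
The work $U_{i,e}$ consists of exactly $N_0\bar\rho_{i,e}U_{i,e}$ jobs. By (6), the expected number of non-prompt jobs is at least $N_0mK/9=n/(576k)$. ∎

### 3.3 Consequences

**Proof of Theorem 2.** The claim is asymptotic, so assume $\varepsilon\le1/6000$. Take $k=\lfloor1/(6000\varepsilon)\rfloor$. Then $\gamma:=1/(576k)\ge10\varepsilon$.

Present at least $16/\gamma^2$ independent copies of the input in succession, separated by gaps of length $K+4$. Let $n$ now be the total number of jobs. Conditional on the earlier copies, the non-prompt fraction in each copy has mean at least $\gamma$. Apply Chebyshev's inequality to the corresponding martingale differences, which lie in $[-1,1]$. With probability at least $3/4$, there are at least $\gamma n/2\ge5\varepsilon n$ non-prompt jobs.

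By Markov's inequality, with probability at least $3/4$ at most $4\varepsilon n$ jobs are rejected. So with probability at least $1/2$, at least $\varepsilon n$ completed jobs have $w_jF_j>k^2$. The expected cost is therefore at least $\frac12k^2(\varepsilon n)^{1/p}$, while the optimum is at most $4n^{1/p}$. ∎

**Proof of the lower bound in Theorem 4.** Use setting (B) with $v_j=1$, $D_j=4/w_j$ and $k=\lfloor1/(600\varepsilon)\rfloor$. The offline schedule completes every job on time. With stretch at most $k^2/4$, only prompt jobs count for the algorithm. By Lemma 10, it loses more than $\varepsilon n$ jobs in expectation. ∎

## 4. Load balancing

### 4.1 An auction for a given target load

Fix a target load $T$ and scale so that $T=1$. Job $j$ may use only machines with $p_{ij}\le1$.

Let $\lambda>0$ and $C\ge1$. Let $h:[0,\infty)\to[0,1]$ be nondecreasing, equal to 0 on $[0,1)$, and equal to 1 on $[C,\infty)$. Put
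$$H(x)=\int_0^xh(s)\,ds,\qquad G(x)=x-H(x).$$
Then $H$ is convex, and $G$ is nondecreasing and constant on $[C,\infty)$. We will choose $h$ so that
$$G(x)\le(1+\lambda)\big(x-H(x+1)+H(x)\big)\qquad\text{for }0\le x\le C.\tag{7}$$

Each job $j$ on a machine $i$ holds a *bid* $b_j$ and has *density* $b_j/p_{ij}$. For $\theta\ge0$, define
$$x_i(\theta)=\min\big(C,\ \text{total size of the jobs on $i$ with density greater than }\theta\big),$$
$$\Psi=\sum_i\int_0^\infty G(x_i(\theta))\,d\theta .$$
Adding $j$ to machine $i$ with bid $b$ increases $\Psi$ by
$$g_{ij}(b)=\int_0^{b/p_{ij}}\big[G(x_i(\theta)+p_{ij})-G(x_i(\theta))\big]\,d\theta.$$
This function is continuous and nondecreasing, with $g_{ij}(0)=0$. It is unbounded, because the integrand equals $p_{ij}$ for large $\theta$.

A new job starts unassigned. While some job $j$ is unassigned, perform the following *placement*.

1. Let $b_j$ be the smallest $b$ with $\max_ig_{ij}(b)=v_j$. Put $j$ on a maximizing machine $i$.
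2. Sort the jobs on $i$ by nonincreasing density. Unassign every job whose predecessors have total size at least $C$.

After each placement, every load is less than $C+1$. We say that placing $j$ *costs* $v_j$.

**Lemma 11.** Assume (7). Let $J$ be the set of jobs placed at least once so far. If $J$ has an assignment with maximum load at most 1, then the total cost of all placements so far is at most $(1+\lambda)v(J)$.

*Proof.* Step 2 does not change $x_i$. Indeed, if a removed job has density greater than $\theta$, then so do the retained jobs, and their total size is at least $C$. This has two consequences. Each $x_i(\theta)$ is nondecreasing over time. Also, each placement of $j$ raises $\Psi$ by exactly $v_j$, so $\Psi$ equals the total cost.

From now on, $x_i$ denotes the current function and $b_j$ the latest bid of $j$. Each job is on at most one machine, so
$$\sum_i\int_0^\infty x_i(\theta)\,d\theta\le\sum_{j\in J}b_j.\tag{8}$$

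Fix an assignment of $J$ with maximum load at most 1, and let $J_i$ be the set of jobs it puts on machine $i$. Take $j\in J_i$. Let $x_i'\le x_i$ be the function of machine $i$ just before the latest placement of $j$. By step 1, at that moment
$$v_j\ge g_{ij}(b_j)=b_j-\int_0^{b_j/p_{ij}}\big[H(x_i'+p_{ij})-H(x_i')\big]\,d\theta .$$
Since $H$ is nondecreasing and convex, it follows that
$$b_j\le v_j+\int_0^\infty\big[H(x_i+p_{ij})-H(x_i)\big]\,d\theta.\tag{9}$$
The integral is finite, because $H(1)=0$ and $x_i(\theta)=0$ for large $\theta$.

For fixed $x$, the function $s\mapsto H(x+s)-H(x)$ is convex and vanishes at 0, so it is superadditive. Since $\sum_{j\in J_i}p_{ij}\le1$, summing (9) gives
$$\sum_{j\in J}b_j\le v(J)+\sum_i\int_0^\infty\big[H(x_i+1)-H(x_i)\big]\,d\theta.$$
Together with (8), this yields
$$\sum_i\int_0^\infty\big[x_i-H(x_i+1)+H(x_i)\big]\,d\theta\le v(J).$$
By (7), $\Psi\le(1+\lambda)v(J)$. ∎

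When the target is feasible, the auction therefore terminates after every arrival. First placements cost $v(J)$, so reassignments cost at most $\lambda v(J)$.

### 4.2 Two choices of $h$

**Small recourse.** For $\lambda\le1$, let $C=\lceil\log_{3/2}(1+1/\lambda)\rceil$. For each integer $k\ge0$, let $h$ take the value
$$h_k=\min\big(1,\ \lambda((3/2)^k-1)\big)$$
on $[k,k+1)$. Both sides of (7) are linear between consecutive integers, so it suffices to check the integers $k\le C$. There, (7) says $(1+\lambda)h_k\le\lambda k+H(k)$. This holds because
$$\lambda k+H(k)=\lambda\sum_{l=0}^{k-1}(3/2)^l=2\lambda\big((3/2)^k-1\big)\ge2h_k.$$

**Small load.** For any $\lambda>0$, let $C=1+1/\lambda$ and $H(x)=(x-C)_+$. Then (7) says $x\le(1+\lambda)\min(x,1/\lambda)$, which holds on $[0,C]$. All loads are less than $2+1/\lambda$.

### 4.3 Proof of Theorem 3

We simulate each arrival before moving any job. The simulation *fails* if a job has no machine with $p_{ij}\le T$, or if the total placement cost exceeds $(1+\lambda)v(J)$. By Lemma 11, failure certifies $\mathrm{OPT}>T$. A failed simulation is discarded. The first target is $T_0=\min_ip_{i1}\le\mathrm{OPT}$.

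**Part (a).** Use the first choice of $h$, with $\lambda=\varepsilon$. On failure, freeze the jobs already assigned, double $T$, and offer the new job to an empty auction. Repeat until it succeeds.

We always have $T\le2\,\mathrm{OPT}$, so the targets used sum to at most $4\,\mathrm{OPT}$. The load is thus at most $4(C+1)\,\mathrm{OPT}=O(\log\frac1\varepsilon)\,\mathrm{OPT}$. The auctions have disjoint job sets, so reassignments cost at most $\varepsilon V$.

Any algorithm with recourse yields one with rejection: simulate it, and reject each job the first time it would move. Loads can only decrease, and the rejected weight is at most the reassignment cost. This proves the rejection bound.

By [CDGK], every deterministic immediate-dispatch algorithm that rejects at most an $\varepsilon$-fraction of the jobs has ratio $\Omega(\log\frac1\varepsilon)$. The same simulation transfers this lower bound to recourse.

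**Part (b).** Use the second choice of $h$, with $\lambda=1/\delta$. Let $T_\ell=(1+\delta)^\ell T_0$ and $D=\lceil\log_{1+\delta}\delta^{-2}\rceil$. *Cohort* $\ell$ consists of the jobs first assigned under target $T_\ell$. The auction for target $T_\ell$ holds the cohorts with index greater than $\ell-D$.

Suppose this auction fails on a new job. Record the current machines of cohort $\ell$ as their *homes*. Increase $\ell$ by one, and simulate a fresh auction on the new job and the cohorts with index greater than $\ell-D$. Keep increasing $\ell$ until such an auction succeeds, and adopt its assignment. Send the older cohorts to their homes permanently.

At its homes, cohort $\ell'$ contributes at most $(2+\delta)T_{\ell'}$ to any machine. The load is therefore at most
$$(2+\delta)\Big(T_\ell+\sum_{\ell'\le\ell-D}T_{\ell'}\Big)\le(2+\delta)(1+\delta+\delta^2)\,T_\ell.$$
Since $T_\ell\le(1+\delta)\mathrm{OPT}$, this is $(2+O(\delta))\,\mathrm{OPT}$.

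Each job takes part in at most $D$ auctions and moves home at most once. Each auction costs at most $1+1/\delta$ times the weight of its jobs. The total cost is at most
$$\big(D(1+1/\delta)+1\big)V=O(\delta^{-2}\log\tfrac1\delta)\,V.$$
Rescaling $\delta$ by a constant completes the proof. ∎

With unit costs, these algorithms use polynomially many arithmetic operations. The number of placements is polynomial, and each placement solves one piecewise-linear equation per machine.

## 5. Removing preemption

We now prove Theorem 5, using the locking rule of [L18, GKL].

Set $u_j=v_j^\gamma$. Take $\gamma=1$ for $(\sum w_jF_j^p)^{1/p}$, so that $y_j=F_j$. Take $\gamma=2$ for $\max w_jF_j$, so that $y_j=w_jF_j$. Let $\eta=\varepsilon/5$ and $\Lambda=\eta^{-\gamma}$. Change the algorithm of Theorem 1(b) in four ways.

1. When a machine starts a job $\kappa$ that is not a ghost, $\kappa$ becomes *locked*. It runs until it is completed or rejected, and moves forward in the list as its ratio rises. A machine with no locked job runs the first job of its list.
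2. Reject $\kappa$ as soon as the jobs admitted to its machine during its lock have total rejection weight greater than $v_\kappa/\eta$.
3. If $l$ is admitted to that machine $i$ and $\kappa$ is still locked after this test, set $d_{\kappa l}=p_{i\kappa}$. Job $\kappa$ gives $l$ the corresponding tokens at that moment.
4. Add $\Lambda u_jp_{ij}$ to $\Delta_{ij}$, and add $\Lambda\sum_ku_kq_k$ to $\Phi$.

Every completed job runs without interruption. Each admitted job counts toward at most one lock, so rule 2 rejects weight at most $\eta V$.

The jobs $l$ to which rule 3 applies for a given $\kappa$ satisfy
$$\sum_lu_l\le\Big(\sum_lv_l\Big)^\gamma\le\Lambda u_\kappa.\tag{10}$$
We check the properties used in Section 2.

*Properties (P1) and (P2).* Property (P1) is immediate. A locked job $\kappa$ was first in its list when it started. So every job now ahead of it is counted in (10). Running $\kappa$ decreases the new $\Phi$ at rate at least
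$$(1+\Lambda)u_\kappa+\sum_{k\text{ behind }\kappa}u_k\ge W_i.$$
When no job is locked, the earlier argument applies. Thus (P2) holds.

*The inequalities (2).* The second follows from (10). For the first, note that $F_k$ is the size of $k$ plus the time for which other jobs run on its machine while $k$ waits. Take another job $l$, and consider the moment when the later of $k$ and $l$ is admitted.

- If $l$ is ahead of $k$, its remaining size is counted in $d_{kk}$ or in $d_{lk}$, as before.
- If $l$ is behind $k$, it can run before $k$ finishes only if it is locked at that moment. In that case rule 3 sets $d_{lk}=p_{il}$.

*Inequality (1).* Its proof used only that a virtual machine has unit speed. It now holds with first term $(1+\Lambda)u_jp_{ij}$.

Hence Lemma 6 holds with $3+\Lambda$ in place of 3, and Lemma 9 holds with $2(3+\Lambda)$ in place of 6. Lemma 7 is unchanged. The rejections counted in Lemma 8 and those of rule 2 total at most $5\eta V=\varepsilon V$. The proof of Theorem 1(b) now applies with an extra factor $O(\Lambda)=O(\varepsilon^{-\gamma})$. ∎

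## 6. What remains open

We do not know whether the exponents in Theorem 5 are optimal. For arbitrary rejection weights, our deterministic constant grows as $p\to1$, and at $p=1$ we obtain $O(1/\varepsilon)$ only with randomization. Theorem 2 does not cover unit flow weights with delayed dispatch.
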